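\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\usepackage{geometry}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\m}{\mathfrak m}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\row}{row}
\DeclareMathOperator{\Ann}{Ann}

\title{The dimension of the variety of commuting triples of matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix an algebraically closed field $\Bbbk$, of any characteristic. Let $C_3(n)$ be the variety of triples of pairwise commuting $n\times n$ matrices over $\Bbbk$.

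We prove that $\dim C_3(n)=\frac{16}{15}n^2+O(n)$. Equivalently, commuting pairs of $n\times n$ matrices have $\frac1{15}n^2+O(n)$ moduli under simultaneous conjugation.

The dimension of the variety of commuting $r$-tuples was known for $r\leq2$, and by the work of Levy, Ngo and \v Sivic for $r\geq 7$. For triples we use an extremal argument, which turns the maximality of a component into linear conditions on the minimal free resolution of its general module.
\end{abstract}

\tableofcontents

\section{Introduction}

Fix an algebraically closed field $\Bbbk$, of any characteristic. For $r,n\in\mathbb N$, let $C_r(n)$ be the variety of $r$-tuples of pairwise commuting $n\times n$ matrices over $\Bbbk$, and let $N_r(n)\subseteq C_r(n)$ be the closed subset of nilpotent tuples. Varieties are allowed to be reducible. A point of $C_r(n)$ is a structure of $\Bbbk[x_1,\dots,x_r]$-module on $\Bbbk^n$, so $\dim C_r(n)-n^2$ is the dimension of the stack of sheaves of length $n$ on $\mathbb A^r$. We consider the problem of finding $\dim C_3(n)$.

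Motzkin and Taussky \cite{MT} and Gerstenhaber \cite{Ge} proved that $C_2(n)$ is irreducible, of dimension $n^2+n$. The variety $C_3(n)$ has a component of dimension $n^2+2n$, whose general member is diagonalisable. In characteristic zero this is the only component for $n\leq 10$ \cite{Si}, but Guralnick \cite{Gu} showed that there are others for $n\geq32$ (see also \cite{HO}, and \cite{NS} for nilpotent triples). Jelisiejew and \v Sivic \cite{JS} classified the components of $C_r(n)$ for $n\leq7$ in characteristic zero. The work closest to ours is that of Levy, Ngo and \v Sivic \cite{LNS}. They proved that $\dim N_r(n)=(r+1)\lfloor n^2/4\rfloor$ for $r\geq7$ and $n\geq4$, in characteristic different from $2$ and $3$, and they deduced the dimension of $C_r(n)$. That dimension is attained by tuples in which all products of two matrices vanish. For $r=3$ such tuples give only about $n^2$ parameters, and as far as we know the leading coefficient of $\dim C_3(n)$ had not been determined.

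We prove the following.

\begin{theorem*}
Both $C_3(n)$ and $N_3(n)$ have dimension $\frac{16}{15}n^2+O(n)$. The implied constant does not depend on $\Bbbk$.
\end{theorem*}

The leading term is attained by modules whose Hilbert function is proportional to $(4,7,4)$. We do not determine the linear term. The theorem also gives the number of moduli of commuting pairs, and the Krull dimension of the cohomology of the third Frobenius kernel of $\mathrm{GL}_n$, with the same error (Corollary \ref{cor:applications}).

Section 2 contains the notation and the lower bound. The lower bound is a parameter count for block triangular matrices, of the kind used in \cite{Gu}, \cite{NS} and \cite{LNS}; the new part of the theorem is the upper bound. We reduce it to a statement about a single module. If the upper bound failed, the function $\dim N_3(n)-n^2$ would somewhere have a ``slope'' $\mu$ much larger than $2n/15$. We call a general module $M$ on a largest component of $N_3(n)$, for such an $n$, \emph{extremal}. We compare $M$ with the modules obtained by attaching or removing a small quotient, as Ellingsrud and Lehn \cite{EL} did for quotients of length one on a surface. The comparison shows that $\mu$ equals $b_1-2b_0$ up to a constant, where the $b_i$ are the Betti numbers of $M$. It also relates the ranks of the first two differentials in the resolution of $M$.

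In Section 3 we use the fact that deforming an extremal module does not change the lengths in its radical and socle filtrations. This forces various kinds of syzygies to vanish, apart from a subspace of bounded dimension.

In Section 4 we restrict the resolution to a general line and deduce that $15(b_1-2b_0)\leq 2n+O(1)$, which proves the theorem. A lemma on matrices of linear forms is left to Appendix \ref{app:nets}.

\section{The dimension problem and the extremal problem}

Write $N(n):=N_3(n)$ and $d(n):=\dim N(n)-n^2$. Thus $d(0)=0$ and $d(n)\leq 2n^2$.

For real numbers $P$ and $Q$, we write $P\lesssim Q$ if $P\leq Q+c$ for an absolute constant $c$, and $P\approx Q$ if $P\lesssim Q\lesssim P$. The error is \emph{additive}, and it does not depend on $n$, on $\Bbbk$ or on the module under consideration. The word \emph{bounded} has the same meaning.

\subsection{Modules and their resolutions}

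Let $S:=\Bbbk[[x,y,z]]$, with maximal ideal $\m$, and let $V:=\langle x,y,z\rangle$ be the space of linear forms. The points of $N(n)$ are the $S$-module structures on $\Bbbk^n$. For a vector space $M$ of finite dimension, write $|M|$ for its dimension and $M^\vee$ for its dual. For an $S$-module $M$ of finite length, let
\begin{equation}
G_i:=\m^iM/\m^{i+1}M,\qquad \soc^iM:=(0:_M\m^i)=(M^\vee/\m^iM^\vee)^\vee .
\end{equation}
Let $0\to F_3\to F_2\to F_1\to F_0\to M\to0$ be the minimal free resolution, with differentials $d_i:F_i\to F_{i-1}$. Put
\begin{equation}
K:=\ker(F_0\to M),\qquad b_i:=\rank F_i,\qquad a:=b_0,\qquad \lambda:=b_1-2b_0 .
\end{equation}
The dual complex resolves $M^\vee$. A prime on an invariant of $M$ means the same invariant of $M^\vee$. For example, $a'=b_3$ and $\lambda'=b_2-2b_3$.

For a module $A$ of finite length there are natural isomorphisms
\begin{equation}\label{eq:duality}
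\Ext^i(A^\vee,M)\cong\Tor_{3-i}(M,A),\qquad \Ext^i(M,A^\vee)\cong\Tor_i(M,A)^\vee .
\end{equation}
We use them freely. Let $r_i(A)$ be the rank of $d_i\otimes A$ over $\Bbbk$, and define
\begin{equation}
\kappa(Y):=|\Ext^1(Y,M)|-|\Hom(Y,M)|-|\Hom(M,Y)| .
\end{equation}
Since $\sum(-1)^ib_i=0$, we have
\begin{equation}\label{eq:kappa}
\kappa(A^\vee)=|\Tor_1(M,A)|-2|M\otimes A|=\lambda|A|+r_1(A)-r_2(A).
\end{equation}

\begin{definition}
A \emph{net} is a linear map $D:P\to V\otimes Q$, where $P$ and $Q$ are vector spaces of finite dimension. For $\xi\in V^\vee$ let $D(\xi):P\to Q$ be its contraction with $\xi$. We put $\col D:=\rank D$ and $\row D:=\big|\sum_\xi \operatorname{im}D(\xi)\big|$.
\end{definition}

The linear part of $d_i$ is a net $D_i:\Tor_i(M,\Bbbk)\to V\otimes\Tor_{i-1}(M,\Bbbk)$, and $D_2'$ is the transpose of $D_2$. For $\xi\ne0$ let $A_\xi:=S/(\ker\xi,\m^2)$, a self-dual module of length $2$. Then
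\begin{equation}\label{eq:ranks}
r_i(S/\m^2)=\col D_i,\qquad r_i\big((S/\m^2)^\vee\big)=\row D_i,\qquad r_i(A_\xi)=\rank D_i(\xi).
\end{equation}
The map $D_i(\xi)$ is a connecting homomorphism for $0\to\Bbbk\to A_\xi\to\Bbbk\to0$, so it is natural in $M$. The image of $D_1$ is the space of \emph{linear relations}
\begin{equation}
K_1:=\ker(V\otimes G_0\to G_1),\qquad \ell:=|K_1|=\col D_1 .
\end{equation}
Finally, define
\begin{equation}
\begin{split}
t_i&:=\big|\ker\big(\Tor_1(M,\Bbbk)\to\Tor_1(M/\m^iM,\Bbbk)\big)\big|,\\
\rho_i&:=\rank\big(\Tor_2(M,\Bbbk)\to\Tor_2(M/\m^iM,\Bbbk)\big),\\
\sigma&:=\rank\big(\Tor_2(M,S/\m^2)\to\Tor_2(M/\m M,S/\m^2)\big).
\end{split}
\end{equation}
The number $t_i$ counts the minimal relations of order greater than $i$, and it decreases with $i$.

\begin{lemma}\label{lem:basic}
For every module $M$ of finite length:
\begin{itemize}
\item[(1)] $|M/\m^2M|=4a-\ell$, $\ t_1=b_1-\ell$, and $|M/\m^3M|\geq10a-3\ell-b_1+t_2$;
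\item[(2)] $\rank\big(D_1\circ D_2(\xi)\big)\leq\rho_1$ and $\rank D_2(\xi)\leq\rho_2+t_2$ for all $\xi$;
\item[(3)] the cokernel of $\Ext^1(\Bbbk,\soc^iM)\to\Ext^1(\Bbbk,M)$ has dimension $t_i'$.
\end{itemize}
\end{lemma}
\begin{proof}
The map defining $t_i$ is $K/\m K\to(K+\m^iF_0)/(\m K+\m^{i+1}F_0)$. For $i=1$ it is $D_1$. For $i=2$ its image is $(K+\m^3F_0)/(\m K+\m^3F_0)$, and $|(\m K+\m^3F_0)/\m^3F_0|\leq3\ell$. This gives (1). By naturality, the composition of $D_2(\xi)$ with this map has rank at most $\rho_i$, which gives (2). The map in (3) is dual to the one defining $t_i'$.
\end{proof}

\subsection{The lower bound}

\begin{proposition}\label{prop:lower}
For $n=15u$, the modules killed by $\m^3$ form a subset of $N(n)$ of dimension at least $\frac{16}{15}n^2$.
\end{proposition}
\begin{proof}
Fix a flag $\Bbbk^n\supset W_1\supset W_2\supset0$ whose subquotients have dimensions $4u,7u,4u$. The triples which lower this flag form a vector space of dimension $3(28+28+16)u^2$. Their commutators lie in $\Hom_\Bbbk(\Bbbk^n/W_1,W_2)$, so commutativity is given by $3\cdot16u^2$ equations. Every component of the solution set therefore has dimension at least $168u^2$.

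The conditions $\m M=W_1$ and $\m^2M=W_2$ are open. They are satisfied by
\begin{equation}
M=\big(S/(x^2,y^2,z)\big)^{\oplus3u}\oplus\big(S/(x^3,y,z)\big)^{\oplus u},
\end{equation}
and when they hold the triple determines the flag. The flag varies in dimension $72u^2$, so we obtain dimension at least $240u^2$.
\end{proof}

\subsection{Extremal modules}

\begin{definition}
A pair $(n,\mu)$, with $n\geq1$ and $\mu\in\mathbb R$, is \emph{critical} if
\begin{equation}\label{eq:critical}
d(n+j)\leq d(n)+\mu j+4j^2\qquad\text{for all integers }j\geq-n .
\end{equation}
\end{definition}

\begin{lemma}\label{lem:critical}
Let $c>0$. If $\mu<\frac2{15}n+c$ for every critical pair $(n,\mu)$, then $d(n)\leq\frac1{15}n^2+cn$ for all $n$.
\end{lemma}
\begin{proof}
Suppose that the conclusion fails at $n_0$. Let $f(u):=\frac1{15}u^2+cu+3\max(u-n_0,0)^2$. The function $d-f$ is zero at $0$, is positive at $n_0$, and tends to $-\infty$. It therefore attains its maximum at an integer $n\geq1$. Put $\mu:=f'(n)\geq\frac2{15}n+c$. Since $f(n+j)\leq f(n)+\mu j+4j^2$, the pair $(n,\mu)$ is critical, contrary to the assumption.
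\end{proof}

\begin{proposition}\label{prop:extremal}
Let $(n,\mu)$ be critical. There is a non-empty open subset $\mathcal G\subseteq N(n)$, stable under transposition $M\mapsto M^\vee$, with the following properties.
\begin{itemize}
\item[(1)] The functions $|\m^iM|$, $|\soc^iM|$, $\col D_2$ and $\sigma$ are locally constant on $\mathcal G$.
\item[(2)] If $M\in\mathcal G$ and $m:=|Y|\leq15$, then $\kappa(Y)\leq\mu m+8m^2$.
\item[(3)] If in addition $Y$ is a quotient of $M$, then $\kappa(Y)\geq\mu m-8m^2$.
\end{itemize}
\end{proposition}
\begin{proof}
For modules $Y$ and $X$ put $T(Y,X):=|\Ext^1(Y,X)|-|\Hom(Y,X)|$. The block triangular commuting triples with submodule $X$ and quotient $Y$ form a vector space $Z^1(Y,X)$, of dimension $|X||Y|+T(Y,X)$. Letting the invariant subspace vary in the Grassmannian adds $|X||Y|$ parameters.

Let $Z\subseteq N(n)$ be a component of maximal dimension. Fix integers $m\leq15$, $\tau$ and $h$. Let $B\subseteq Z\times N(m)$ be the set of pairs $(M,Y)$ with $T(Y,M)=\tau$ and $|\Hom(M,Y)|=h$, so that $\kappa(Y)=\tau-h$. Let $B_0\subseteq B$ be the subset where $Y$ is a quotient of $M$. Both sets are constructible and stable under $\mathrm{GL}_n\times\mathrm{GL}_m$.

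Assume that $B$ dominates $Z$. Consider the pairs consisting of $M^+\in N(n+m)$ and a submodule $M$ with $(M,M^+/M)\in B$. They form a set of dimension at least $\dim Z+2nm+\tau$. Each quotient $Y$ which occurs satisfies $|\Hom(M^+,Y)|\leq h+m^2$. As $\dim N(m)\leq3m^2$, the submodules belonging to a given $M^+$ depend on at most $h+3m^2$ parameters. Hence
\begin{equation}
d(n+m)\geq d(n)+\tau-h-4m^2,
\end{equation}
and \eqref{eq:critical} gives $\tau-h\leq\mu m+8m^2$.

Assume that $B_0$ dominates $Z$. The pairs consisting of $M\in Z$ and a submodule $X$ with $(M,M/X)\in B_0$ form a set of dimension at least $\dim Z+h-m^2$. For $Y=M/X$, the long exact sequence gives $T(Y,X)\leq\tau+m^2$. So the same set has dimension at most $\dim N(n-m)+3m^2+2m(n-m)+\tau+m^2$. Hence
\begin{equation}
d(n-m)\geq d(n)-(\tau-h)-4m^2,
\end{equation}
and \eqref{eq:critical} gives $\tau-h\geq\mu m-8m^2$.

Only finitely many of the sets $B$ and $B_0$ are non-empty, and the functions in (1) are constructible. Thus (1), (2) and (3) hold on a dense open subset of $Z$, which we may take to be disjoint from the other components. Form the union over all $Z$ of maximal dimension, and intersect it with its transpose.
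\end{proof}

We call $M$ \emph{extremal} if it belongs to $\mathcal G$ for some critical pair. Then $M^\vee$ is extremal too, so each statement below has a dual form.

\begin{corollary}\label{cor:ranks}
Let $M$ be extremal.
\begin{itemize}
\item[(1)] We have $\lambda\approx\lambda'\approx\mu$, $\ b_3\approx a$, and $b_2\approx b_1=2a+\lambda$.
\item[(2)] If $|A|\leq15$, then $r_2(A)\gtrsim r_1(A)$.
\item[(3)] If $|A|\leq15$ and $A^\vee$ is a quotient of $M$, then $r_2(A)\approx r_1(A)$.
\end{itemize}
\end{corollary}
\begin{proof}
We have $\kappa(\Bbbk)=\lambda$ and $\lambda-\lambda'=b_3-b_0$, which gives (1). The rest follows from \eqref{eq:kappa}.
\end{proof}

\section{Deformations of extremal modules}

Throughout this section $M\in\mathcal G$ is extremal. Let $\pi:M\to Y$ be a surjection with kernel $X$, and let $\varepsilon\in\Ext^1(Y,X)$ be its extension class. For $e=(e_x,e_y,e_z)\in Z^1(Y,X)$ and $t\in\Bbbk$, let $M_t$ be the vector space $M$ with the operators
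\begin{equation}\label{eq:family}
x+te_x\pi,\qquad y+te_y\pi,\qquad z+te_z\pi .
\end{equation}
This is an extension of $Y$ by $X$ with class $\varepsilon+t[e]$. Since $\mathcal G$ is open in $N(n)$, we have $M_t\in\mathcal G$ for $t$ in a neighbourhood of $0$. By Proposition \ref{prop:extremal}(1), the spaces $\soc^iM_t$ and $\Hom(M_t,\Bbbk)$ form vector bundles on this neighbourhood.

\subsection{The socle filtration}

\begin{proposition}\label{prop:socle}
Let $I$ be an ideal with $\m^2\subseteq I\subseteq\m$. Let $\varphi\in(M/IM)^\vee$ be general, and let $A:=S\varphi\subseteq M^\vee$. Then $r_1(A)\leq r_1(S/I)$, and:
\begin{itemize}
\item[(1)] if $\soc^{i+1}M\not\subseteq IM$, then $t_i'\lesssim r_1(A)$;
\item[(2)] $\rank\big(\Tor_2(M,\Bbbk)\to\Tor_2(M/IM,\Bbbk)\big)\lesssim r_1(A)$.
\end{itemize}
\end{proposition}
\begin{proof}
The first inequality holds because $A$ is a quotient of $S/I$. Let $\pi:M\to Y:=A^\vee$ be the natural surjection, with kernel $X$. The socle of $Y$ is a line $\Bbbk v$. Let $j$ be minimal with $\soc^jM\not\subseteq IM$. As $\varphi$ is general, $\pi(\soc^jM)\ne0$.

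Let $e\in Z^1(Y,X)$. For $t$ near $0$ the submodule $\pi(\soc^jM_t)$ is non-zero, so $v$ has a lift $v_t\in\soc^jM_t$. The three operators \eqref{eq:family} send $v_t$ into $X\cap\soc^{j-1}M_t=\soc^{j-1}X$. Therefore the restriction of $\varepsilon+t[e]$ to $\Bbbk v$ comes from $\Ext^1(\Bbbk,\soc^{j-1}X)$. Comparing two values of $t$, we find that the same is true of $[e]$. So the image of
\begin{equation}\label{eq:restriction}
\Ext^1(Y,X)\to\Ext^1(Y,M)\to\Ext^1(\Bbbk,M)
\end{equation}
is contained in the image of $\Ext^1(\Bbbk,\soc^{j-1}M)$.

The cokernel of the first map in \eqref{eq:restriction} embeds in $\Ext^1(Y,Y)$, which has bounded dimension. The second map is $\Tor_2(M,A)\to\Tor_2(M,\Bbbk)$. Its cokernel has dimension at most $r_2(A)$, since the cycles have this codimension in $F_2\otimes A$. By Corollary \ref{cor:ranks}(3), the image of \eqref{eq:restriction} has codimension $\lesssim r_1(A)$. Now (1) follows from Lemma \ref{lem:basic}(3), and (2) follows from $\soc^{j-1}M\subseteq IM$.
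\end{proof}

\begin{corollary}\label{cor:linear}
We have $\rho_1\approx0$ and $\ell'\lesssim\row D_2\lesssim2a+\lambda-\ell$.
\end{corollary}
\begin{proof}
Taking $I=\m$ in Proposition \ref{prop:socle}(2) gives $\rho_1\approx0$. By Lemma \ref{lem:basic}(2), $\row D_2\leq|\ker D_1|+3\rho_1$. By Corollary \ref{cor:ranks}(2) for $M^\vee$ and $A=S/\m^2$, we have $\row D_2=\col D_2'\gtrsim\ell'$.
\end{proof}

For a quotient of length $2$ the same argument gives more.

\begin{proposition}\label{prop:direction}
Let $\xi\in V^\vee$ be non-zero, and assume that $r:=\rank D_1(\xi)<a$. Then $\rho_2\lesssim2a-\ell+8r$.
\end{proposition}
\begin{proof}
Choose coordinates with $\ker\xi=\langle y,z\rangle$. Put $I:=(x^2,y,z)$ and $U:=\{u\in M:xu\in IM\}$. Since $|M/IM|=2a-r$, we have
\begin{equation}
|U/\m M|=r,\qquad|\m U/\m^2M|\leq3r,\qquad|IM/\m^2M|=2a-\ell+r .
\end{equation}
Keep the notation of the proof of Proposition \ref{prop:socle}. As $r<a$, we have $A\cong A_\xi$, and $Y$ has a basis $w,v$ with $v=xw$. Let $l$ be minimal with $\soc^lM\not\subseteq U$. Then $j\leq l-1$, and $\pi(\soc^lM)=Y$ because $\varphi$ is general.

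For $t$ near $0$, lift $v$ to $\soc^jM_t$ and $w$ to $\soc^lM_t$. These lifts represent $\varepsilon+t[e]$ by a cocycle whose values on $v$ lie in $\soc^{j-1}X\subseteq IM$, and whose values on $w$ lie in $\soc^{l-1}X\subseteq U$. By taking a difference, we may assume that $e$ itself has these properties. The cocycle conditions on $w$ give
\begin{equation}
e_y(v)=xe_y(w)-ye_x(w),\qquad e_z(v)=xe_z(w)-ze_x(w).
\end{equation}
So every class in the image of \eqref{eq:restriction} is represented by an element of $IM\times\m U\times\m U$. In $\Ext^1(\Bbbk,M/\m^2M)$ such classes span a space of dimension at most $2a-\ell+7r$. The image of \eqref{eq:restriction} has codimension $\lesssim r$, and the result follows.
\end{proof}

\subsection{Quadratic syzygies of the linear relations}

Let $Y:=(S/\m^2)^\vee$. Since $S/\m^2$ has Betti numbers $1,6,8,3$, the module $Y$ is generated by $V^\vee$, and its minimal relations are the eight linear ones. Thus $\Tor_1(Y,\Bbbk)$ is the hyperplane of traceless tensors in $V\otimes V^\vee$.

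\begin{lemma}\label{lem:sigma}
If some surjection $\pi:M\to Y$ is also surjective on $\Tor_1(-,\Bbbk)$, then $\sigma\approx0$ and $\col D_2\approx\ell$.
\end{lemma}
\begin{proof}
The second claim is Corollary \ref{cor:ranks}(3). For the first, let $X:=\ker\pi$ and $e\in Z^1(Y,X)$. Every $\psi\in\Hom(M,\Bbbk)$ extends to a family $\psi+t\psi_1+\cdots\in\Hom(M_t,\Bbbk)$. The coefficient of $t$ gives $\psi e_x\pi=-\psi_1x$, and likewise for $y$ and $z$. This says that $\pi^*\psi_*[e]=0$ in $\Ext^1(M,\Bbbk)$. By assumption $\pi^*$ is injective on $\Ext^1(Y,\Bbbk)$, so $\psi_*[e]=0$.

Thus $\Ext^1(Y,M)\to\Ext^1(Y,M/\m M)$ vanishes on the image of $\Ext^1(Y,X)$, which has bounded codimension. By \eqref{eq:duality}, the rank of this map is $\sigma$.
\end{proof}

\begin{proposition}\label{prop:dichotomy}
Assume that $\soc^2M\cap\m M\not\subseteq\m^2M$. Then at least one of the following holds:
\begin{itemize}
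\item[(1)] $\sigma\approx0$ and $\col D_2\approx\ell$;
\item[(2)] $\rank D_1(\xi)\approx0$ for some non-zero $\xi\in V^\vee$.
\end{itemize}
\end{proposition}
\begin{proof}
We first construct deformations of $M$ which move its linear relations. For $f\in\m F_0$, write $\bar f\in V\otimes G_0$ for its linear part. Choose $w\in\m F_0$ whose image $w_0\in M$ lies in $\soc^2M\setminus\m^2M$. Then $\bar w\notin K_1$.

Let $h\in K_1^\vee$ vanish on the images of all the maps $D_1\circ D_2(\xi)$. By Lemma \ref{lem:basic}(2) and Corollary \ref{cor:linear}, this is a bounded number of linear conditions. Send each element $g$ of a fixed basis of $F_1$ to $h(\overline{d_1g})w_0$. As $\m^2w_0=0$, the resulting homomorphism kills $d_2(F_2)$. So it defines
\begin{equation}
\eta:K\to Sw_0,\qquad \eta(f)\equiv h(\bar f)w_0\pmod{\m w_0}.
\end{equation}
After a bounded number of further linear conditions on $h$, the map $\eta$ vanishes on $K\cap Sw=\Ann(w_0)w$. It then extends to $K+Sw$ with $\eta(w)=0$. Let $H\subseteq K_1^\vee$ be the subspace defined by all these conditions. Its codimension is at most an absolute constant $c_0$.

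Let $h\in H$, let $p:K+Sw\to Sw_0$ be the projection, and put $M^{(t)}:=F_0/\ker(p+t\eta)$. This is a flat family of modules of length $n$ with $M^{(0)}=M$. Hence, for all but finitely many $t$, the module $M^{(t)}$ is extremal and has the same invariants $\ell$, $\col D_2$ and $\sigma$ as $M$. Its space of linear relations contains
\begin{equation}
K_1^{(t)}:=\{q-th(q)\bar w:q\in K_1\},
\end{equation}
and equals it, since both spaces have dimension $\ell$.

Next we look for a quotient as in Lemma \ref{lem:sigma}. A functional $\varphi$ on $V\otimes G_0$ is a map $G_0\to V^\vee$, so it induces $\Phi_\varphi:V\otimes G_0\to V\otimes V^\vee$ with $\operatorname{tr}\circ\,\Phi_\varphi=\varphi$. The restriction $\Phi_\varphi|_{K_1}$ fails to be surjective exactly when $\varphi$ kills $(\tau\otimes1)K_1$ for some non-zero $\tau\in\operatorname{End}V$.

If $\rank D_1(\xi)\leq c_0+8$ for some $\xi\ne0$, then (2) holds. Otherwise every space $(\tau\otimes1)K_1$ has dimension greater than $c_0+8$. Since $[\tau]$ varies in $\mathbb P^8$, the functionals which kill one of these spaces form a set of codimension greater than $c_0$. So we can choose $\varphi$ such that $h:=\varphi|_{K_1}$ lies in $H$ and $\Phi_\varphi|_{K_1}$ is surjective.

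Choose a functional $\varphi_0$ with $\varphi_0(K_1)=0$ and $\varphi_0(\bar w)=1$. For general $u\in\Bbbk$ put $\chi:=\varphi_0+u\varphi$ and $t:=u/\chi(\bar w)$. Then $t$ is general and $\Phi_\chi|_{K_1}$ is surjective. For $q\in K_1$ we have
\begin{equation}
\Phi_\chi\big(q-th(q)\bar w\big)=\Phi_\chi(q)-\frac{\operatorname{tr}\Phi_\chi(q)}{\operatorname{tr}\Phi_\chi(\bar w)}\,\Phi_\chi(\bar w).
\end{equation}
Thus $\Phi_\chi$ maps $K_1^{(t)}$ onto the traceless tensors. It follows that $\chi:G_0\to V^\vee$ is surjective, and that it lifts to a surjection $M^{(t)}\to Y$ which is surjective on $\Tor_1(-,\Bbbk)$. Lemma \ref{lem:sigma} gives (1) for $M^{(t)}$, and hence for $M$.
\end{proof}

\section{The length of an extremal module}

Let $M$ be an extremal module of length $n$. Our aim is the inequality
\begin{equation}\label{eq:goal}
n\gtrsim\tfrac{15}2\lambda .
\end{equation}
It is unchanged when $M$ is replaced by $M^\vee$, and it is trivial when $\lambda\lesssim0$.

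\subsection{Restriction to a general line}

Let $\omega:=|(\soc^2M+\m^2M)/\m^2M|$. By Lemma \ref{lem:basic}(1),
\begin{equation}\label{eq:mass}
n\geq|M/\m^2M|+|\soc^2M|-\omega\approx8a-\ell-\ell'-\omega .
\end{equation}
Let $\Omega\subseteq V\otimes G_0$ be the preimage of the image of $\soc^2M\cap\m M$ in $G_1$. We regard this inclusion as a net. It contains $K_1$, and $|\Omega|=\ell+\omega$ if $\soc^2M\subseteq\m M$.

Fix $\xi\ne0$ at which both $\Omega$ and $\Omega'$ have maximal rank, and choose coordinates with $\ker\xi=\langle x,y\rangle$ and $\xi(z)=1$. Let $R:=S/(x,y)=\Bbbk[[z]]$ and $H_i:=\Tor_i(M,R)$. These are the Koszul homology modules of $x,y$ on $M$. Hence
\begin{equation}
|H_1|=|H_0|+|H_2|\leq2n,\qquad H_0'=H_2^\vee .
\end{equation}
The $R$-module $H_0$ is a sum of $a$ cyclic modules, and exactly $s:=\rank D_1(\xi)$ of them have length one. Let $L$ be the largest of their lengths.

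\begin{lemma}\label{lem:line}
If $1\leq j\leq\min(L,15)$, then $j\lambda\approx|H_1/z^jH_1|-|H_0/z^jH_0|$.
\end{lemma}
\begin{proof}
The self-dual module $A:=R/z^jR$ is a quotient of $M$, so $\kappa(A^\vee)\approx j\lambda$. We have $|M\otimes A|=|H_0/z^jH_0|$ and $|\Tor_1(M,A)|=|H_1/z^jH_1|+|H_0/z^jH_0|$. Now apply \eqref{eq:kappa}.
\end{proof}

\subsection{The case \texorpdfstring{$\max(L,L')\geq2$}{max(L,L') at least 2}}

\begin{proposition}\label{prop:caseone}
If $\max(L,L')\geq2$, then \eqref{eq:goal} holds.
\end{proposition}
\begin{proof}
We may assume that $L\geq L'$. If $L\geq15$, Lemma \ref{lem:line} gives $15\lambda\lesssim|H_1|\leq2n$. Otherwise it gives
\begin{equation}
L\lambda\lesssim|H_1|-|H_0|=|H_2|\leq s'+L(b_3-s'),
\end{equation}
so that $\lambda\lesssim a-s'/2$. Since $A_\xi$ is a quotient of $M$, Corollary \ref{cor:ranks} gives $s\approx\rank D_2(\xi)\gtrsim s'$. The reverse inequality $s'\gtrsim s$ follows in the same way if $L'\geq2$, and from $s'=b_3\approx a$ if $L'=1$. Therefore
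\begin{equation}\label{eq:s}
s\approx s',\qquad 8\lambda\lesssim8a-4s .
\end{equation}

These conclusions are symmetric in $M$ and $M^\vee$. We now drop the assumption $L\geq L'$ and assume instead that $\ell'\leq\ell$. By Corollary \ref{cor:linear}, $\ell'\lesssim a+\lambda/2$.

Let $I:=(x,y,z^2)$. If $\soc^2M\not\subseteq IM$, Proposition \ref{prop:socle}(1) gives $a+\lambda/2\lesssim b_2-\ell'=t_1'\lesssim s\leq a$, and so $\lambda\lesssim0$. We may thus assume that $\soc^2M\subseteq IM$. Then $\Omega\subseteq K_1+\langle x,y\rangle\otimes G_0$, so the maximal rank of $\Omega$ is $s$. Lemma \ref{lem:net} gives $\ell+\omega+\row D_1\leq4s$. By \eqref{eq:mass} and \eqref{eq:s},
\begin{equation}
n\gtrsim8\lambda+\row D_1-\ell' .
\end{equation}
If $\row D_1=a$, the right side is $\gtrsim\frac{15}2\lambda$. If $\row D_1<a$, then some surjection $F_0\to S$ maps $K$ into $\m^2$, so $S/\m^2$ is a quotient of $M$. In that case $\row D_1\approx\row D_2\gtrsim\ell'$ by Corollaries \ref{cor:ranks} and \ref{cor:linear}, and $n\gtrsim8\lambda$.
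\end{proof}

\subsection{The case \texorpdfstring{$L=L'=1$}{L=L'=1}}

Assume now that $L=L'=1$. Then $D_1(\xi)$ is surjective, so $\gamma:=\ell-a$ is non-negative, and likewise $\gamma'$. Moreover $|H_1|=b_0+b_3\approx2a$.

\begin{lemma}\label{lem:counts}
The following inequalities and their duals hold:
\begin{itemize}
\item[(1)] $2\lambda\lesssim\rank D_2(\xi)\leq\rho_2+t_2$;
\item[(2)] $\gamma\lesssim a-\lambda$ and $\gamma+\gamma'\lesssim\lambda$;
\item[(3)] $2\lambda+\gamma\lesssim\col D_2+\sigma$;
\item[(4)] $|M/\m^3M|\gtrsim5a-3\gamma+\lambda-\rho_2$.
\end{itemize}
\end{lemma}
\begin{proof}
The kernel of $d_1\otimes R$ is a direct summand of $F_1\otimes R$, of rank $a+\lambda$. Since $D_1(\xi)$ is surjective, its reduction modulo $z$ is $\ker D_1(\xi)$. By the Smith normal form, it has a basis $\{\zeta_i\}$ for which there are elements $g_i\in F_2$ with
\begin{equation}
d_2g_i\equiv z^{e_i}\zeta_i\pmod{(x,y)},\qquad e_i\geq1,\qquad\sum_ie_i=|H_1| .
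\end{equation}
Let $m_1$ be the number of $i$ with $e_i=1$, and $m_3$ the number with $e_i\geq3$. Then $m_1=\rank D_2(\xi)$, and
\begin{equation}\label{eq:blocks}
m_1-m_3\geq\sum_i(2-e_i)\approx2\lambda .
\end{equation}
With Lemma \ref{lem:basic}(2) this proves (1). Part (2) follows from (1) and Corollary \ref{cor:linear}, since $\rank D_2(\xi)\leq\row D_2$. Part (4) follows from (1) and Lemma \ref{lem:basic}(1).

For (3), let $q_i\in K_1$ be the image under $D_1$ of the reduction of $\zeta_i$. The $q_i$ span a space of dimension $\ell-a=\gamma$. Those with $e_i=1$ lie in the image of $D_1\circ D_2(\xi)$, which has bounded dimension. So there is a set $J$ of indices with $e_i=2$, of cardinality $\gtrsim\gamma-m_3$, such that $\{q_i\}_{i\in J}$ is linearly independent.

Let $P\subseteq F_2$ be the $\Bbbk$-span of the $g_i$ with $e_i=1$ or $i\in J$. Let $P_0:=\{g\in P:d_2g\in\m^2F_1\}$, which has codimension at most $\col D_2$ in $P$. An element of $P_0$ has the form $g=\sum_{i\in J}c_ig_i$, and it defines a class in $\Tor_2(M,S/\m^2)$. Consider the composition
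\begin{equation}
\Tor_2(M,S/\m^2)\to\Tor_1(M,\m^2/\m^3)\to\Tor_1(M/\m M,\m^2/\m^3)=(\m^2/\m^3)\otimes V\otimes G_0,
\end{equation}
in which the first map is the connecting homomorphism. By naturality it factors through $\Tor_2(M/\m M,S/\m^2)$, so its rank is at most $\sigma$. The coefficient of $z^2$ in the image of $g$ is $\sum c_iq_i$, so it is injective on $P_0$. Thus $\col D_2+\sigma\geq|P|\gtrsim m_1+\gamma-m_3$, and (3) follows from \eqref{eq:blocks}.
\end{proof}

\begin{proposition}\label{prop:casetwo}
If $L=L'=1$ and $\soc^2M\subseteq\m^2M$, then \eqref{eq:goal} holds.
\end{proposition}
\begin{proof}
The hypotheses are symmetric in $M$ and $M^\vee$. Suppose first that $(S/\m^2)^\vee$ is a quotient of $M$ or of $M^\vee$, say of $M$. Then $2\lambda\lesssim\col D_2\approx a+\gamma\lesssim2a-\lambda$, so $3\lambda\lesssim2a$. By \eqref{eq:mass} and Lemma \ref{lem:counts}(2),
\begin{equation}
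n\gtrsim6a-\gamma-\gamma'\gtrsim6a-\lambda\gtrsim8\lambda .
\end{equation}

Suppose now that it is a quotient of neither. Take $I=\m^2$, and let $\varphi$ and $A$ be as in Proposition \ref{prop:socle}. Then $W:=\{v\in V:v\varphi=0\}$ is non-zero. We use a standard argument on locally linearly dependent operators, which goes back to Amitsur \cite{Am}. If $v\in W$ and $\psi\in(M/\m^2M)^\vee$, then $v\psi\in V\varphi$. For otherwise $|V(\varphi+t\psi)|>|V\varphi|$ for general $t$, whereas $\varphi$ is general. Hence each $v\in W$ induces a map $G_0\to G_1$ of rank at most $2$, and
\begin{equation}
r_1(A)=a|V/W|-|G_1/WG_0|\lesssim2a-|G_1|=\gamma .
\end{equation}
By Proposition \ref{prop:socle}(2) we have $\rho_2\lesssim\gamma$, and dually $\rho_2'\lesssim\gamma'$.

If $\soc^3M\not\subseteq\m^2M$, then $t_2'\lesssim\gamma$ by Proposition \ref{prop:socle}(1). Lemma \ref{lem:counts} gives $2\lambda\lesssim\gamma'+\gamma\lesssim\lambda$, so $\lambda\lesssim0$. If $\soc^3M\subseteq\m^2M$, then Lemma \ref{lem:counts}(2) and (4) give
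\begin{equation}
n\geq|M/\m^2M|+|\soc^3M|\gtrsim(3a-\gamma)+(5a-4\gamma'+\lambda)\gtrsim3a+6\lambda\gtrsim9\lambda .
\end{equation}
In both cases \eqref{eq:goal} follows.
\end{proof}

The remaining case contains the general modules with Hilbert function $(4u,7u,4u)$, for which $a=4u$, $\lambda=2u$ and $\gamma=\gamma'=u$.

\begin{proposition}\label{prop:casethree}
If $L=L'=1$ and $\soc^2M\not\subseteq\m^2M$, then \eqref{eq:goal} holds.
\end{proposition}
\begin{proof}
Again the hypotheses are symmetric. We have $t_1'\approx a+\lambda-\gamma'$. Proposition \ref{prop:socle}(1) with $I=\m^2$ gives $t_1'\lesssim\ell=a+\gamma$. Together with Lemma \ref{lem:counts}(2), this yields
\begin{equation}\label{eq:short}
\gamma+\gamma'\approx\lambda,\qquad3\lambda\lesssim2a .
\end{equation}
If $\soc^2M\not\subseteq\m M$, the same proposition with $I=\m$ gives $a+\lambda\lesssim\gamma'\lesssim a-\lambda$, so $\lambda\lesssim0$. We may therefore assume that $\soc^2M\subseteq\m M$, and likewise for $M^\vee$. Then $\omega\leq|G_1|=3a-\ell$, and \eqref{eq:mass} gives $n\gtrsim4a-\gamma'$. Averaging this with its dual, we obtain $n\gtrsim4a-\lambda/2$. So \eqref{eq:goal} holds as soon as
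\begin{equation}\label{eq:half}
2\lambda\lesssim a .
\end{equation}

We now apply Proposition \ref{prop:dichotomy}. In its case (1), Lemma \ref{lem:counts}(3) gives $2\lambda+\gamma\lesssim a+\gamma$, which is \eqref{eq:half}.

In its case (2), there is $\xi_0\ne0$ with $\rank D_1(\xi_0)\approx0$. Since $\lambda\lesssim a$, we may assume that $a$ exceeds any given absolute constant. Then $A_{\xi_0}$ is a quotient of $M$, and Corollary \ref{cor:ranks} gives
\begin{equation}
\rank D_1'(\xi_0)\lesssim\rank D_2(\xi_0)\approx\rank D_1(\xi_0)\approx0 .
\end{equation}
So the situation is still symmetric, and by \eqref{eq:short} we may assume that $2\gamma\lesssim\lambda$. Proposition \ref{prop:direction} gives $\rho_2\lesssim a-\gamma$.

If $\soc^1M\not\subseteq\m^3M$, then $\soc^3M^\vee\not\subseteq\m M^\vee$. Proposition \ref{prop:socle}(1) for $M^\vee$ gives $t_2\approx0$, and Lemma \ref{lem:counts}(1) gives \eqref{eq:half}. If $\soc^1M\subseteq\m^3M$, then Lemma \ref{lem:counts}(4) and \eqref{eq:short} give
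\begin{equation}
n\geq b_3+|M/\m^3M|\gtrsim5a-2\gamma+\lambda\gtrsim5a\gtrsim\tfrac{15}2\lambda .
\end{equation}
This completes the last case.
\end{proof}

\subsection{Main theorem}

\begin{theorem}\label{thm:main}
There is an absolute constant $c$ such that, for every algebraically closed field and every $n$,
\begin{equation}
\tfrac{16}{15}n^2-cn\leq\dim N_3(n)\leq\dim C_3(n)\leq\tfrac{16}{15}n^2+cn .
\end{equation}
\end{theorem}
\begin{proof}
For the lower bound, apply Proposition \ref{prop:lower} with $u=\lfloor n/15\rfloor$, and pad the matrices with zeros.

Let $(n,\mu)$ be a critical pair, and let $M$ be an extremal module for it. By Corollary \ref{cor:ranks}(1) and Propositions \ref{prop:caseone}, \ref{prop:casetwo} and \ref{prop:casethree}, we have $\mu\approx\lambda\lesssim\frac2{15}n$. By Lemma \ref{lem:critical}, there is an absolute constant $c_1$ with $d(n)\leq\frac1{15}n^2+c_1n$ for all $n$.

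Finally, stratify $C_3(n)$ by the dimensions $n_1,\dots,n_k$ of the joint generalised eigenspaces. The decomposition of $\Bbbk^n$ depends on $n^2-\sum n_i^2$ parameters, and each joint eigenvalue on three. So the stratum has dimension at most
\begin{equation}
n^2+\sum_i\big(d(n_i)+3\big)\leq\tfrac{16}{15}n^2+(c_1+3)n ,
\end{equation}
as required.
\end{proof}

Recall that the \emph{modality} of an action of an algebraic group on a variety $P$ is $\max_j(\dim P_j-j)$, where $P_j$ is the union of the orbits of dimension $j$.

\begin{corollary}\label{cor:applications}
The following hold.
\begin{itemize}
\item[(1)] The conjugation action of $\mathrm{GL}_n$ on $C_2(n)$ has modality $\frac1{15}n^2+O(n)$.
\item[(2)] In characteristic $p\geq3$, the even cohomology ring of the third Frobenius kernel of $\mathrm{GL}_n$ has Krull dimension $\frac{16}{15}n^2+O(n)$.
\end{itemize}
\end{corollary}
\begin{proof}
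Over a pair whose orbit has dimension $j$, the fibre of $C_3(n)\to C_2(n)$ is the centraliser of the pair, of dimension $n^2-j$. So the modality in (1) is $\dim C_3(n)-n^2$.

By a theorem of Suslin, Friedlander and Bendel \cite{SFB1}, \cite{SFB2}, the spectrum of the ring in (2) is homeomorphic to the variety of commuting triples of matrices whose $p$th powers vanish. This variety is contained in $N_3(n)$, and for $p\geq3$ it contains the family used for the lower bound.
\end{proof}

\appendix
\section{On nets of bounded rank}\label{app:nets}

The following lemma was used in Proposition \ref{prop:caseone}. Its proof follows the argument of Flanders \cite{Fl}.

\begin{lemma}\label{lem:net}
Let $D:P\to V\otimes Q$ be a net, and let $s:=\max_\xi\rank D(\xi)$. Then $\col D+\row D\leq4s$.
\end{lemma}
\begin{proof}
Passing to a quotient of $P$ and a subspace of $Q$, we may assume that $|P|=\col D$ and $|Q|=\row D$. Choose $\xi_0\ne0$ with $\rank D(\xi_0)=s$, and a plane $E\subseteq V^\vee$ complementary to $\xi_0$. In suitable bases,
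\begin{equation}
D(\xi_0)=\begin{pmatrix}1_s&0\\0&0\end{pmatrix},\qquad D(\xi)=\begin{pmatrix}B_{11}(\xi)&B_{12}(\xi)\\B_{21}(\xi)&B_{22}(\xi)\end{pmatrix}\quad\text{for }\xi\in E .
\end{equation}
Since $D(\xi_0+t\xi)$ has rank at most $s$, its Schur complement $tB_{22}-t^2B_{21}(1+tB_{11})^{-1}B_{12}$ is zero. Hence $B_{22}(\xi)=0$ and $B_{21}(\xi)B_{12}(\xi)=0$. In particular $\rank B_{12}(\xi)+\rank B_{21}(\xi)\leq s$.

Let $\xi_1,\xi_2$ be a basis of $E$. As $D$ is injective, the kernels of $B_{12}(\xi_1)$ and $B_{12}(\xi_2)$ meet only in $0$. So $\rank B_{12}(\xi)\geq(|P|-s)/2$ for general $\xi$. By transposition, $\rank B_{21}(\xi)\geq(|Q|-s)/2$ for general $\xi$. Adding these inequalities gives $|P|+|Q|\leq4s$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Am} S. A. Amitsur, \emph{Generalized polynomial identities and pivotal monomials}, Trans. Amer. Math. Soc. 114 (1965).
\bibitem{EL} G. Ellingsrud and M. Lehn, \emph{Irreducibility of the punctual quotient scheme of a surface}, Ark. Mat. 37 (1999).
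\bibitem{Fl} H. Flanders, \emph{On spaces of linear transformations with bounded rank}, J. London Math. Soc. 37 (1962).
\bibitem{Ge} M. Gerstenhaber, \emph{On dominance and varieties of commuting matrices}, Ann. of Math. 73 (1961).
\bibitem{Gu} R. M. Guralnick, \emph{A note on commuting pairs of matrices}, Linear Multilinear Algebra 31 (1992).
\bibitem{HO} J. Holbrook and M. Omladi\v c, \emph{Approximating commuting operators}, Linear Algebra Appl. 327 (2001).
\bibitem{JS} J. Jelisiejew and K. \v Sivic, \emph{Components and singularities of Quot schemes and varieties of commuting matrices}, J. Reine Angew. Math. 788 (2022).
\bibitem{LNS} P. D. Levy, N. V. Ngo and K. \v Sivic, \emph{Commuting varieties and cohomological complexity theory}, J. London Math. Soc. 106 (2022).
\bibitem{MT} T. S. Motzkin and O. Taussky, \emph{Pairs of matrices with property L. II}, Trans. Amer. Math. Soc. 80 (1955).
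\bibitem{NS} N. V. Ngo and K. \v Sivic, \emph{On varieties of commuting nilpotent matrices}, Linear Algebra Appl. 452 (2014).
\bibitem{Si} K. \v Sivic, \emph{On varieties of commuting triples III}, Linear Algebra Appl. 437 (2012).
\bibitem{SFB1} A. Suslin, E. M. Friedlander and C. P. Bendel, \emph{Infinitesimal 1-parameter subgroups and cohomology}, J. Amer. Math. Soc. 10 (1997).
\bibitem{SFB2} A. Suslin, E. M. Friedlander and C. P. Bendel, \emph{Support varieties for infinitesimal group schemes}, J. Amer. Math. Soc. 10 (1997).
\end{thebibliography}

\end{document}
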